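# Density classification in one dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bušić, Fatès, Mairesse and Marcovici asked whether a two-state cellular automaton on $\mathbb Z$, started from independent Bernoulli($p$) bits, can converge to all zeros for every $p<1/2$ and to all ones for every $p>1/2$. We show that it can, by proving their conjecture for two of their three candidates: the deterministic modified traffic rule, and the nearest-neighbour majority-traffic rule with any parameter $\alpha\in(0,1/2)$. Convergence is almost sure, with a stretched-exponential error bound.

## 1. Introduction

Let $X^0\in\{0,1\}^{\mathbb Z}$ have independent Bernoulli($p$) entries, and let $X^t$ be its evolution under a deterministic or probabilistic cellular automaton. Put $\sigma(p)=0$ for $p<1/2$ and $\sigma(p)=1$ for $p>1/2$. The automaton *classifies the density* if $\mathbb P_p(X^t_0=\sigma(p))\to1$ for every $p\ne1/2$.

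The *traffic rule* $T$ (rule 184) replaces every occurrence of $10$ by $01$. We study two modifications of it.

* The **modified traffic rule** of Kari and Le Gloannec [7], see also Kůrka [8], is $K=R\circ T$. The filter $R$ flips the $1$ in every occurrence of $0010$ and the $0$ in every occurrence of $1011$. The rule $K$ has radius 3.
* The **majority-traffic rule** $M_\alpha$ of Fatès [4] has radius 1. Independently at each cell and time, it applies the three-cell majority rule with probability $\alpha$, and the traffic rule otherwise.

### Previous results

Bušić, Fatès, Mairesse and Marcovici [2] found density classifiers on $\mathbb Z^d$ for $d\ge2$ and on regular trees. They left $\mathbb Z$ open. Their Conjecture 1 states that $K$, the rule $M_\alpha$ for $0<\alpha<\alpha_c$ (for some $0<\alpha_c\le1/2$), and the Gács–Kurdyumov–Levin (GKL) rule [6] all classify the density.

The best previous result for these rules is due to Taati [12]: $K$ and GKL classify correctly when $p$ is within $1/576$ of $0$ or $1$. He records as open the existence of any binary one-dimensional classifier. He also asks whether $M_\alpha$, with $\alpha$ fixed, classifies even strongly biased configurations.

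On finite rings, no binary rule classifies every input correctly [9, 2]. Fatès [4] obtained arbitrarily small error by letting $\alpha$ depend on the ring size.

### New results

**Theorem 1.** *There is $\gamma>0$ such that, for the modified traffic rule, every $p\neq1/2$ and every $t\ge0$,*
$$\mathbb P_p\big(X^t_0\ne\sigma(p)\big)\le 2^{19}\exp\big(-|2p-1|\,(t/47)^\gamma\big).$$
*At $p=1/2$, both constant configurations are almost surely limit points of $(X^t)$.*

**Theorem 2.** *Let $0<\alpha<1/2$. There is $\beta>0$ such that, for the majority-traffic rule $M_\alpha$ and every $p\ne1/2$, there are $c,C>0$ with*
$$\mathbb P_p\big(X^t_0\ne\sigma(p)\big)\le C\exp(-ct^\beta)\qquad(t\ge0).$$

By Borel–Cantelli, in both models every cell almost surely fixates at $\sigma(p)$ when $p\neq1/2$. This solves the density classification problem on $\mathbb Z$ and answers both of Taati's questions above. It proves the conjecture of [2] for $K$ and for $M_\alpha$, with $\alpha_c=1/2$. We do not settle the GKL case; see Section 6.

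**Corollary 3.** *Consider the ring $\mathbb Z/n\mathbb Z$.*

1. *Fix $p\neq 1/2$. From Bernoulli($p$) input, each of these automata reaches the constant configuration $\sigma(p)$ within $(\log n)^{O(1)}$ steps, with probability tending to 1.*
2. *Among the inputs with exactly $k\neq n/2$ ones, the fraction that $K$ fails to classify correctly is at most $Cn^2\exp(-c|2k/n-1|\,n^\gamma)$, for absolute constants $c,C>0$.*

### Method

Neither rule is monotone in the usual order. The key observation is that both are monotone in the sums $x_i+x_{i+1}$. Together with symmetry and a parity argument, this shows that at $p=1/2$ constant intervals of length proportional to $t$ occur at time $t$ with probability bounded below. Two such intervals erase whatever lies between them. This gives a decision tree that rarely reads any given input bit, and hence a sharp threshold.

For $M_\alpha$ we must also show that the update noise does not swamp the initial bias. We do this by a renormalisation of influences.

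The use of decision trees to prove sharp phase transitions follows Duminil-Copin, Raoufi and Tassion [3]. The description of rule 184 by pairs is classical [1].

## 2. Tools

Intervals are intersected with $\mathbb Z$. A function is *local* if it depends on finitely many coordinates.

### 2.1 The pair order

Define the sets of *black* and *white* pairs of a configuration $x$ by
$$B(x)=\{i:x_i=x_{i+1}=1\},\qquad W(x)=\{i:x_i=x_{i+1}=0\}.$$
A black pair and a white pair are at distance at least 2. Write
$$x\preceq y\quad\text{if}\quad B(x)\subseteq B(y)\ \text{ and }\ W(x)\supseteq W(y).$$
Equivalently, $x_i+x_{i+1}\le y_i+y_{i+1}$ for all $i$.

Throughout, a function of configurations is called *increasing* if it is nondecreasing for the preorder $\preceq$. Since $x\le y$ implies $x\preceq y$, an increasing function is also nondecreasing in each bit.

The map $x\mapsto(1-x_{1-i})_{i\in\mathbb Z}$ is a symmetry of $T$, $R$ and $M_\alpha$. It exchanges black with white, left with right, and $p$ with $1-p$. We refer to it simply as *symmetry*. It reduces the error bounds in both theorems to $1/2<p<1$, the case $p=1$ being trivial.

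### 2.2 Three standard facts

**Harris's inequality.** Coordinatewise nondecreasing local functions of independent bits are nonnegatively correlated.

**Russo's formula.** For a local function $f$ of independent Bernoulli($p$) bits, $\frac{d}{dp}\mathbb E_pf=\sum_i\mathbb E_p\nabla_if$. Here $\nabla_if$ is the value of $f$ with bit $i$ set to 1, minus its value with bit $i$ set to 0.

**The OSSS inequality** [10, §3.3]. Let $\omega=(\omega_i)_{i\in\mathbb Z}$ be independent random variables, each taking finitely many values. For a real local function $F$, put
$$\mathrm{Inf}_i(F)=\mathbb E|F(\omega)-F(\omega^{(i)})|,$$
where $\omega^{(i)}$ is $\omega$ with coordinate $i$ independently resampled. Suppose a local function $g$ with values in $[0,1]$ is computed by a randomised decision tree that queries coordinate $i$ with probability $\delta_i$. Then
$$|\mathrm{Cov}(F,g)|\le\sum_i\delta_i\,\mathrm{Inf}_i(F).\tag{1}$$

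### 2.3 Shielding

**Lemma 4.** *For every integer $m\ge2$ and $\kappa\in(0,1]$ there is $\gamma>0$ with the following property. Let $N>0$, and let $g(\omega)\in[0,1]$ depend only on the coordinates in a finite set $V$. Suppose that for every $i\in V$ and every integer $1\le s\le N$ there is an event $H_{i,s}$ such that:*

* *$H_{i,s}$ is determined by the $\omega_j$ with $s<|j-i|\le ms$;*
* *$\mathbb P(H_{i,s})\ge\kappa$;*
* *for every $\omega\in H_{i,s}$, changing $\omega_i$ does not change $g(\omega)$.*

*Then every local $F$ satisfies*
$$|\mathrm{Cov}(F,g)|\le N^{-\gamma}\sum_{i\in V}\mathrm{Inf}_i(F).$$

*Proof.* For $N<1$ this follows from (1) by querying all of $V$. Otherwise let $b=2m+1$ and $n=\lfloor\log_bN\rfloor+1$. Choose $U$ uniformly in $\{0,\dots,b^n-1\}$. Let $d_0(i),\dots,d_{n-1}(i)$ be the base-$b$ digits of $i+U$ modulo $b^n$, least significant first, and set
$$\rho(i)=\sum_{k<n}2^k\,\mathbf 1\{d_k(i)=m\}.$$

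Process $V$ in order of increasing $\rho$, breaking ties from left to right. Skip coordinate $i$ if $g$, with the previously queried coordinates fixed at their values, does not depend on $\omega_i$. Otherwise query it. At every stage the restricted function is independent of all skipped coordinates, so this procedure computes $g$.

Suppose $d_k(i)=m$ and $b^k<|j-i|\le mb^k$. Then $d_l(j)=d_l(i)$ for $l>k$, while $d_k(j)\ne m$. Hence $\rho(j)<\rho(i)$. Thus all coordinates of $V$ on which $H_{i,b^k}$ depends are processed before $i$. If that event also occurs, $i$ is skipped.

For fixed $i$, the $n$ events $\{d_k(i)=m\}\cap H_{i,b^k}$ are independent, because the digits are independent and the annuli are disjoint. Each has probability at least $\kappa/b$. Therefore
$$\delta_i\le(1-\kappa/b)^n\le N^{-\gamma},\qquad\gamma=-\log_b(1-\kappa/b).$$
Apply (1). ∎

## 3. The modified traffic rule

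**Lemma 5.** *For every configuration $x$,*
$$i\in B(Tx)\iff i+1\in B(x)\ \text{ and }\ i-1\notin W(x),\tag{2}$$
$$i\in B(Rx)\iff \exists\, a\in\{0,1,2\}:\ \ i+a\in B(x)\ \text{ and }\ W(x)\cap[i-a,i+a]=\varnothing.\tag{3}$$
*The symmetric formulas describe the white pairs. Consequently, $x\preceq y$ implies $Kx\preceq Ky$.*

*Proof.* The definitions of $T$ and $R$ give the following table.

| $x_ix_{i+1}$ | $i\in B(Tx)$ iff | $i\in B(Rx)$ iff |
|---|---|---|
| $11$ | $x_{i+2}=1$ | always |
| $01$ | $x_{i-1}=x_{i+2}=1$ | $x_{i-1}=x_{i+2}=1$ |
| $10$ | never | $x_{i+2}=x_{i+3}=1$ and $x_{i-2}x_{i-1}\ne00$ |
| $00$ | never | never |

Each row agrees with (2) and (3). The right-hand sides of (2) and (3) remain true when $B(x)$ grows and $W(x)$ shrinks. With symmetry, this gives the last assertion. ∎

In particular, under $K$ black pairs propagate only to the left and white pairs only to the right, by between 1 and 3 places per step.

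Part (a) of the next lemma is related to observations in [8, 2]. Part (c) is the eroder property of [7]. We include the short proofs.

**Lemma 6.**

* (a) *If $i<j$, $i\in B(K^tx)$ and $j\in W(K^tx)$, then $j-i\ge2t+2$.*
* (b) *If $i\in B(x)$ and $W(x)\cap[i-8t,i]=\varnothing$, then $[i-3t,i-t]\subseteq B(K^tx)$.*
* (c) *If $x=1$ outside an interval of $\ell\ge1$ cells, then $K^{3\ell}x\equiv1$.*

*Proof.* (a) Let $d(x)\in[2,\infty]$ be the least distance from a black pair to a white pair on its right. By (2), $d(Tx)\ge d(x)+2$. It remains to show that $d(Rx)\ge d(x)$.

Let $i<j$ with $i\in B(Rx)$ and $j\in W(Rx)$. Take the witnesses $i+a\in B(x)$ and $j-b\in W(x)$ from (3) and its symmetric version. If $j-b<i+a$, the exclusion conditions force $j-b<i-a$ and $j+b<i+a$. Adding these gives $j<i$, a contradiction. Hence $i\le i+a<j-b\le j$, so $j-i\ge d(x)$.

(b) The interval $[i-5t,i]$ contains no white pair during the first $t$ steps, including between the applications of $T$ and $R$. By (2) and (3), a black pair $k\in[i-3u,i-u]$ at time $u<t$ therefore produces black pairs at $k-1$, $k-2$ and $k-3$. Induct on $u$.

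(c) Let the interval be $[1,\ell]$. The cells in $[\ell+1,\infty)$ remain 1. At time $t$ the white pairs lie in $[1+t,\ell-1]$, so none is left at time $\ell$. At time $\ell+s$, the black pairs therefore include
$$(-\infty,-1-\ell-s]\cup[\ell+1-3s,\infty).$$
This is all of $\mathbb Z$ when $s=\ell+1$. ∎

By Lemma 5, an increasing local function of $X^t=K^tX^0$ is nondecreasing in each initial bit. Harris's inequality therefore applies to such functions, and their expectations are nondecreasing in $p$.

**Lemma 7.** *For $p\ge1/2$ and $t\ge1$,*
$$\mathbb P_p\big([0,t]\subseteq B(X^{2t})\big)\ge2^{-19}.$$

*Proof.* We may take $p=1/2$. The events that $B(X^t)$ meets $[-t,0]$ and that $W(X^t)$ meets $[0,t]$ are disjoint by Lemma 6(a). They have equal probability by symmetry. Hence
$$\mathbb P\big(W(X^t)\cap[0,t]=\varnothing\big)\ge1/2.\tag{4}$$

The bits $X^t_0$ and $X^t_{6t+1}$ are independent and identically distributed, so they agree with probability at least $1/2$. Their distance is odd, so when they agree the configuration cannot alternate all the way between them. By symmetry and translation invariance,
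$$\mathbb P\big(B(X^t)\cap[0,6t]\ne\varnothing\big)\ge1/4.\tag{5}$$

Apply Harris's inequality to (5) and fourteen translates of (4). With probability at least $2^{-16}$, the set $B(X^t)$ meets $[0,6t]$ and $W(X^t)$ misses $[-8t,6t]$. By Lemma 6(b), $B(X^{2t})$ then contains an interval of length $2t$ inside $[-3t,5t]$. It therefore contains one of the eight intervals $[jt,(j+1)t]$, $-3\le j\le4$. A union bound and translation invariance finish the proof. ∎

**Proof of Theorem 1.** Let $1/2\le p<1$. For $s\ge1$ define
$$H_{i,s}=\{X^{2s}_j=1\text{ whenever }7s<|j-i|\le277s\}.$$
This event is determined by the initial bits $X^0_j$ with $s<|j-i|\le283s$. By Lemma 7 and Harris's inequality, its probability is at least an absolute constant $\kappa>0$.

On $H_{i,s}$, the configuration $X^{2s}$ agrees within distance $277s$ of $i$ with one that equals 1 outside an interval of $15s$ cells. By Lemma 6(c), and since the radius is 3,
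$$X^{47s}_j=1\qquad\text{for }|j-i|\le142s.\tag{6}$$
At time $47s$, the bit $X^0_i$ cannot have affected any cell farther than $141s$ from $i$. Thus, on $H_{i,s}$, changing $X^0_i$ does not change $X^t$ for any $t\ge47s$.

Fix $t\geq1$. Let $g=\mathbf 1\{0\in B(X^t)\}$ and $\theta(p)=\mathbb E_pg$. Since $g$ is nondecreasing in the initial bits, Russo's formula gives
$$\sum_i\mathrm{Inf}_i(g)=2p(1-p)\theta'(p)\le\theta'(p)/2.$$
Lemma 4, with $F=g$, $m=283$ and $N=t/47$, now yields
$$\frac{d}{dp}\log\frac{\theta(p)}{1-\theta(p)}\ge2\,(t/47)^\gamma.$$

We also have $\theta(1/2)\ge2^{-19}$. For even $t$ this follows from Lemma 7. For odd $t$, note that $\{0,1\}\subseteq B(X^{t-1})$ implies $0\in B(X^t)$, and the former event has probability at least $2^{-19}$. Integrating from $1/2$ to $p$ proves the error bound.

At $p=1/2$, the events $H_{0,283^k}$ are independent and have probability at least $\kappa$. Almost surely infinitely many occur, so (6) shows that the all-one configuration is a limit point. By symmetry, so is the all-zero configuration. ∎

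## 4. The structure of the majority-traffic rule

Fix $0<\alpha<1/2$ and put $v=1-2\alpha\in(0,1)$. In this section constants depend only on $\alpha$. Write $x'$ for the configuration one step after $x$, and $Mf(x)=\mathbb Ef(x')$.

### 4.1 Tails and monotonicity

A *black run* is a maximal interval of $B(x)$. Its *tail* is its right endpoint, if finite. A *white run* is a maximal interval of $W(x)$, and its tail is its left endpoint. Distinct tails of the same colour are at least 3 apart.

The majority and traffic rules differ only on the patterns $110$ and $100$, which correspond exactly to black and white tails. We can therefore perform an update by *marking* each tail independently with probability $\alpha$ and using the majority rule at marked tails. Checking the four values of $x_ix_{i+1}$ shows that $i\in B(x')$ exactly when one of the following holds:

* (i) $i+1\in B(x)$ and $i-1\notin W(x)$;
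* (ii) $i$ is a marked black tail;
* (iii) $i-1$ is a marked black tail, and $i+1$ is not a marked white tail.

The symmetric statement describes $W(x')$.

**Lemma 8.** *Let $x\preceq y$. Suppose that a tail of $x$ and a tail of $y$ have the same mark whenever they have the same colour and are at distance at most 1. Then $x'\preceq y'$.*

*Proof.* By symmetry it suffices to show $B(x')\subseteq B(y')$. Condition (i) passes from $x$ to $y$. For (ii) and (iii), let $j$ be a marked black tail of $x$. Let $k\ge j$ be the right endpoint, possibly infinite, of the black run of $y$ containing $j$.

If $k\ge j+2$, then $j,j+1\in B(y')$ by (i). If $k=j+1$, then $k$ is marked, and $j,j+1\in B(y')$ by (i) and (ii).

If $k=j$, then $j\in B(y')$ by (ii). Moreover, if $j+2$ is a marked white tail of $y$, it is a white tail of $x$ and so is marked in $x$. Thus (iii) also passes from $x$ to $y$. ∎

**Lemma 9.** *Evolutions from $x\preceq y$ can be coupled so that they remain ordered. In particular, $M$ preserves increasing functions. Increasing local functions of $X^t$ are nonnegatively correlated, and their expectations are nondecreasing in $p$.*

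*Proof.* A tail in one configuration is within distance 1 of at most one tail of the same colour in the other. We can therefore couple the marks as Lemma 8 requires. This proves everything except the correlation statement.

By (i)–(iii), for fixed $x$, an increasing function of $x'$ is nondecreasing in the marks of black tails and nonincreasing in those of white tails. Harris's inequality gives $M(fg)\ge(Mf)(Mg)$ for increasing local $f$ and $g$. Induct on $t$, using Harris's inequality at $t=0$. ∎

### 4.2 Attaching the noise to the tails

By (i)–(iii), $B(x')$ is the union of the images of the black runs of $x$. The image of $[a,j]$ is the possibly empty interval $[a',j']$, where
$$a'=\begin{cases}a&\text{if }a-2\in W(x),\\ a-1&\text{otherwise,}\end{cases}\qquad
j'=\begin{cases}j-1&\text{if $j$ is unmarked,}\\ j&\text{if $j$ is marked and $j+2$ is a marked white tail,}\\ j+1&\text{otherwise.}\end{cases}$$
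In the middle case we call the tail *blocked*. The tail *survives*, at position $j'$, if the image is nonempty and $j'$ is a black tail of $x'$. Every tail of $x'$ comes from exactly one tail of $x$, and tails of the same colour keep their order. For a single block, this random-walk description appears in [11].

In a *driven evolution*, each position $i$ carries a sequence $\xi_i$ of marks. The tail initially at $i$, if there is one, uses the successive terms of $\xi_i$ for as long as it survives. If all terms are independent Bernoulli($\alpha$) variables, independent of the initial configuration, this evolution has the law of $M_\alpha$. The cells and the sequences carried by the tails evolve by a deterministic local rule, so information travels at bounded speed.

Call a sequence *$D$-regular* if, in every stretch of $n$ consecutive terms, the number of marks differs from $\alpha n$ by at most $D$.

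**Lemma 10.** *Let $(x^s)$ be driven by $D$-regular sequences, where $D\ge1$. The following hold for as long as the sequences last.*

* (a) *A black tail surviving to time $s$ has displacement $-vs+O(D)$. A white one has displacement $vs+O(D)$.*
* (b) *If $i<j$, $i\in B(x^s)$ and $j\in W(x^s)$, then $j-i\ge2vs-O(D)$.*
* (c) *Distinct tails of $x^s$ of the same colour are at least $cs-O(D)$ apart.*
* (d) *If $W(x^0)=\varnothing$ and $i\in B(x^0)$, then $[i-s,\,i-vs-CD]\subseteq B(x^s)$.*
* (e) *If $x^0=1$ outside an interval of $\ell$ cells, then $x^s\equiv1$ for $s\ge C(\ell+D)$.*

*Proof.* (a), (b). Without blocking, a black tail has displacement within $2D$ of $-vs$. Blocking only decreases this displacement, and symmetrically it only increases that of a white tail.

If a black tail lies to the left of a white tail, it did so one step earlier, since they are at least 2 apart and each moved by at most 1. Hence it did so at time 0, and their distance at time $s$ is at least $2+2vs-4D$.

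Between a black pair and a white pair to its right there are two such tails, which proves (b). Blocking requires distance 2, so it occurs only at times $s\le2D/v$. This proves (a).

(c) Suppose two black tails are at distance $d$ at time $s$. By (a), their distance was at most $d+O(D)$ at all earlier times. By (b), no white pair lies between them after a time $s_1=O(d+D)$. From then on, the left endpoint of the right-hand run moves left by at least 1 per step. It must stay to the right of the left-hand tail, so (a) gives $(1-v)(s-s_1)\le d+O(D)$. Thus $s=O(d+D)$.

(d) No white pair ever appears. Follow the run containing $i$ through its images and mergers. It never vanishes, and its left endpoint moves left by at least 1 per step. Its right endpoint is infinite or is a tail that started at a position at least $i$. Apply (a).

(e) Let the interval be $[1,\ell]$. The cells in $[\ell+1,\infty)$ remain 1. By (a), all white tails, and hence all white pairs, are gone after $O(\ell+D)$ steps. From then on, the left endpoint of the right-infinite black run moves left by at least 1 per step. The left-infinite black run ends at a position at least $-vs-O(D)$. Since $v<1$, the two runs merge within $O(\ell+D)$ steps. ∎

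Hoeffding's inequality and a union bound give the following.

> **(R)** For large $\tau$, any $\tau^2$ given random sequences of length at most $\tau$ are all $\tau^{2/3}$-regular, except with probability at most $\exp(-\tau^{1/3})$.

Since information travels at bounded speed, Lemma 10 therefore applies to $M_\alpha$ for $\tau$ steps in any given window of size $O(\tau)$, with $D=\tau^{2/3}$, outside an event of this probability.

In particular, (d) has the following local form. As $s\to\infty$, with probability tending to 1, simultaneously for all $i$ in a given window of size $O(s)$,
$$i\in B(X^t),\quad W(X^t)\cap[i-3s,i+3s]=\varnothing\quad\Longrightarrow\quad[i-s,\,i-s+\alpha s]\subseteq B(X^{t+s}).\tag{7}$$

## 5. Proof of Theorem 2

### 5.1 A finite-size criterion

Let $q_p(t)$ be the probability that $X^t$ is not identically 1 on $[0,t]$. The next lemma is a standard multiscale argument in the spirit of Gács [5].

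**Lemma 11.** *There are $\varepsilon,\beta,t_0>0$, depending only on $\alpha$, with the following property. If $q_p(t)\le\varepsilon$ for some $t\ge t_0$, then there are $c,C>0$ such that $\mathbb P_p(X^u_0=0)\le Ce^{-cu^\beta}$ for all $u$.*

*Proof.* Let $A\ge8$ be a large integer. The state on $[0,At]$ at time $At$ depends on $X^t$ only through $[-At,2At]$. Cover this window by $3A$ intervals $[jt,(j+1)t]$. The restrictions of $X^t$ to two of them are independent if their indices differ by at least 4.

Thus, except with probability $9A^2q_p(t)^2$, all zeros of $X^t$ in the window lie in an interval of $5t$ cells. By Lemma 10(e) and (R), if $A$ and then $t$ are large,
$$q_p(At)\le9A^2q_p(t)^2+\exp(-t^{1/3}).$$
Take $\varepsilon=(18eA^2)^{-1}$ and $t_0$ large. Induction gives $18A^2q_p(A^kt)\le\exp(-2^k)$.

For $A^kt\le u<A^{k+1}t$, a zero at the origin at time $u$ requires a zero within distance $A^{k+1}t$ at time $A^kt$. This has probability at most $2Aq_p(A^kt)$. The lemma follows with $\beta=\log2/\log A$. ∎

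It therefore suffices to derive a contradiction from the following assumption.

> **(A)** There is $p_1\in(1/2,1)$ such that $q_{p_1}(t)>\varepsilon$ for all $t\ge t_0$.

We assume (A) for the rest of this section. Constants may now also depend on $p_1$.

### 5.2 Both colours occur at every scale

**Lemma 12.** *For every $\lambda\ge1$ there is $\kappa(\lambda)>0$ such that, for all large even $t$, all $p\in[1/2,p_1]$ and both $\sigma\in\{0,1\}$,*
$$\mathbb P_p\big(X^t=\sigma\text{ on }[-\lambda t,\lambda t]\big)\ge\kappa(\lambda).$$

*Proof.* We first show that, for fixed $p$,
$$\liminf_{t\to\infty}\mathbb P_p\big(B(X^t)\cap[0,2t]\ne\varnothing\big)>0
\quad\Longrightarrow\quad
\liminf_{t\to\infty}\mathbb P_p\big(X^{2t}=1\text{ on }[-2\lambda t,2\lambda t]\big)>0.\tag{8}$$

By Lemma 10(b), with probability tending to 1 every black pair $i\in[0,2t]$ of $X^t$ is followed by an interval $[i,i+vt]$ free of white pairs. Such an interval contains one of a bounded number of deterministic intervals of length $\lfloor vt/3\rfloor$. By a union bound and translation invariance, a given interval of that length is free of white pairs with probability bounded below.

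By the correlation inequality of Lemma 9, with probability bounded below $B(X^t)$ meets $[0,2t]$ and $W(X^t)$ misses $[-3t,5t]$. By (7), with probability bounded below $B(X^{2t})$ then contains an interval of length $\lfloor\alpha t\rfloor$ inside $[-t,2t]$. Another union bound and application of Lemma 9 prove (8).

*Ones.* The bits $X^t_0$ and $X^t_{2t+1}$ are independent. The parity argument for (5), followed by monotonicity in $p$, gives
$$\mathbb P_p\big(B(X^t)\cap[0,2t]\ne\varnothing\big)\ge1/4\qquad(p\ge1/2).\tag{9}$$
Apply (8) at $p=1/2$ and use monotonicity.

*Zeros.* By the symmetric version of (8) and monotonicity, it suffices to show that
$$\liminf_{t\to\infty}\mathbb P_{p_1}\big(W(X^t)\cap[0,2t]\ne\varnothing\big)>0.$$
Suppose this probability tends to 0 along a subsequence. Fix a large integer $N$ and let $s=Nt$. Along the subsequence, $W(X^t)$ misses $[-10s,10s]$ with probability tending to 1.

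For $t\ge 2$, the events that $B(X^t)$ meets $[5jt,5jt+2t]$, $j\in\mathbb Z$, are independent. By (9), if $N$ is large, then with probability at least $1-\varepsilon/2$ every interval of length $\alpha s$ in $[0,4s]$ meets $B(X^t)$.

By (7), we get $[0,2s]\subseteq B(X^{t+s})$ with probability at least $1-\varepsilon/2-o(1)$. This contradicts (A). ∎

### 5.3 Renormalising influences

For a local function $f$, let $\operatorname{osc}_{z,\ell}f(x)$ be the maximum minus the minimum of $f$ over configurations that agree with $x$ outside $[z-\ell,z+\ell]$. Define
$$J_s(f)=\frac1s\sum_{z\in\mathbb Z}\mathbb E_p\operatorname{osc}_{z,6s}f(X^s).$$
This measures the total sensitivity of $f$ to changes of size comparable to $s$, made at time $s$.

**Proposition 13.** *There are an integer $L\ge2$ and an even integer $r_0$ such that, for all even $r\ge r_0$, all $p\in[1/2,p_1]$ and all increasing local $f$,*
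$$J_{Lr}(f)\le\tfrac12\,J_r(M^{Lr-r}f).$$

*Proof.* Put $S=Lr$ and $h=M^{S-r}f$. Constants in this proof do not depend on $L$, $r$, $p$ or $f$. The notation $o(1)$ refers to $r\to\infty$ with $L$ fixed, uniformly in $p$ and $f$.

Construct the process as follows. Up to time $r$, use an independent coin at each cell and time. From time $r$ to time $S$, use a driven evolution with independent sequences $\xi_i$. Let $\omega_k$ consist of all initial bits, coins and sequences indexed by positions in $[kr,(k+1)r)$.

The $\omega_k$ are independent. For $r\le u\le S$, the state at position $j$ and time $u$ depends only on those $\omega_k$ with $|kr-j|\le Cu$. Set
$$F=f(X^S),\qquad I=\sum_k\mathrm{Inf}_k(F)<\infty,\qquad \Delta_\lambda(z)=\mathbb E\operatorname{osc}_{z,\lambda S}f(X^S).$$
Below, *regular* means $D$-regular with $D=S^{2/3}=o(r)$.

We will show that $J_S(f)$ is a small multiple of $I$, and that $I\le3J_r(h)$.

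**Step 1: oscillations are bounded by covariances.** Fix $\lambda\geq1$. Let $\Lambda=[z-2\lambda S,z+2\lambda S]$, and let $G^\sigma_z$ be the indicator that $X^S=\sigma$ on $\Lambda$. Define
$$f^+(x)=\min\{f(y):y\succeq x,\ y=1\text{ on }\Lambda\},\qquad
f^-(x)=\max\{f(y):y\preceq x,\ y=0\text{ on }\Lambda\}.$$
These functions are increasing. They are also local, since $y$ can be taken equal to 1, respectively 0, outside the cells on which $f$ depends.

Every $y$ allowed in the definition of $f^+(x)$ dominates every modification of $x$ inside $[z-\lambda S,z+\lambda S]$. The reverse holds for $f^-$. Hence
$$f^-\le f\le f^+,\qquad\operatorname{osc}_{z,\lambda S}f\le f^+-f^-.$$
Also $F=f^+(X^S)$ when $G^1_z=1$, and $F=f^-(X^S)$ when $G^0_z=1$. Lemmas 9 and 12 give
$$\mathrm{Cov}(F,G^1_z)\ge\kappa(2\lambda)\,\mathbb E[f^+(X^S)-F],\qquad
-\mathrm{Cov}(F,G^0_z)\ge\kappa(2\lambda)\,\mathbb E[F-f^-(X^S)].$$
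Adding these,
$$\kappa(2\lambda)\,\Delta_\lambda(z)\le|\mathrm{Cov}(F,G^0_z)|+|\mathrm{Cov}(F,G^1_z)|.\tag{10}$$
Apply (1) with the tree that queries every coordinate on which $G^\sigma_z$ depends, and sum over $z$. This gives
$$\frac1S\sum_z\Delta_\lambda(z)\le C_\lambda I.\tag{11}$$

**Step 2: the cost of rare local events.** Call $\omega_k$ *near $z$* if $|kr-z|\le C_0S$, where $C_0$ is a constant large enough for Steps 3 and 4. Choose a constant $\lambda_0$ so large that changes to these coordinates, or to $X^r$ within distance $6r$ of $z$, affect $X^S$ only inside $[z-\lambda_0S,z+\lambda_0S]$. Then
$$O_z=\operatorname{osc}_{z,\lambda_0S}f(X^S)$$
does not depend on the coordinates near $z$. If an event $E$ is determined by these coordinates and independent copies of them, it follows that
$$\mathbb E[\mathbf 1_EO_z]=\mathbb P(E)\,\Delta_{\lambda_0}(z).\tag{12}$$

**Step 3: shielding.** Take $\lambda=6$ in the definition of $G^\sigma_z$. Define $\widetilde X$ and $\widetilde G^\sigma_z$ from $\omega$ in the same way as $X$ and $G^\sigma_z$, after replacing each irregular sequence $\xi_i$ by one fixed regular sequence. By (R), $\mathbb P(G^\sigma_z\ne\widetilde G^\sigma_z)=o(1)$.

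Let $F'$ be $F$ with all coordinates near $z$ resampled. It is independent of $G^\sigma_z-\widetilde G^\sigma_z$, and $|F-F'|\le O_z$. By (12),
$$|\mathrm{Cov}(F,G^\sigma_z-\widetilde G^\sigma_z)|
=\big|\mathbb E[(F-F')(G^\sigma_z-\widetilde G^\sigma_z)]\big|
\le o(1)\,\Delta_{\lambda_0}(z).\tag{13}$$

We now check the hypotheses of Lemma 4 for $g=\widetilde G^\sigma_z$. Fix a coordinate $k$ and an integer $1\le s\le L$, and put $u=sr$. For a suitable constant $C_1$, the coordinates $\omega_l$ with $|l-k|\le s$ affect $\widetilde X^u$ only within distance $C_1u$ of $kr$. For a constant $C_2$ chosen below, let
$$H_{k,s}=\{\widetilde X^u_j=1\text{ whenever }C_1u<|j-kr|\le C_2u\}.$$
This event is determined by the $\omega_l$ with $s<|l-k|\le ms$, for a constant $m$. By Lemma 12 and (R), its probability is at least $\kappa(C_2)/2$ for large $r$.

The sequences driving $\widetilde X$ are regular for every $\omega$, and $D\le u$ for large $r$. By Lemma 10(e), if $\widetilde X^u$ were 1 everywhere outside the central interval, it would be identically 1 at time $C_3u$. Here $C_3$ is a constant, and we assume $C_3u\le S$.

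Choose $C_2$ large in terms of $C_3$. Since information travels at bounded speed, on $H_{k,s}$ the configuration $\widetilde X^{C_3u}$ equals 1 on a neighbourhood of the whole region that $\omega_k$ can have affected. That region contains no tails, so the subsequent evolution does not depend on $\omega_k$.

Lemma 4 therefore applies with $N=L/C_3$ and some exponent $\gamma_1>0$ independent of $L$. It gives
$$|\mathrm{Cov}(F,\widetilde G^\sigma_z)|\le CL^{-\gamma_1}\sum_{k:\,|kr-z|\le C_0S}\mathrm{Inf}_k(F).$$
Combine this with (10) and (13), sum over $z$, and use (11) for the error term:
$$J_S(f)\le\big(CL^{-\gamma_1}+o(1)\big)\,I.\tag{14}$$

**Step 4: resampling a block is dominated by writing ones at time $r$.** Fix $k$ and $z\in[kr,(k+1)r)$. Write $x=X^r$. Let $\hat x$, $\hat\xi$ and $\hat F$ be the versions of $x$, $\xi$ and $F$ obtained by resampling $\omega_k$. Then $(x,\xi)$ and $(\hat x,\hat\xi)$ agree outside $[z-2r,z+2r]$.

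Let $E$ be the event that one of the following fails within distance $C_4S$ of $z$, where $C_4$ is a large constant:

* all the sequences $\xi_i$ and $\hat\xi_i$ are regular;
* in each of $x$ and $\hat x$, distinct tails of the same colour are more than $c_1r$ apart.

For a small constant $c_1\in(0,1)$, we have $\mathbb P(E)=o(1)$. This follows from (R) and Lemma 10(c), the latter applied to the law of the first $r$ steps.

Let $w$ be the leftmost point of $[z+4r,z+5r]$ at distance at least $c_1r/10$ from every tail of $x$. If there is none, put $w=z+4r$. Outside $E$ such a point exists for large $r$, because an interval of length $c_1r$ contains at most two tails.

Let $y$ be $x$ with ones written on $[z-4r,w]$. Then $y\succeq x$ and $y\succeq\hat x$. Drive $y$ with the sequences $\xi$ for $S-r$ steps, and let $Y$ be the value of $f$ on the result. We claim that
$$Y\ge\max(F,\hat F)\quad\text{outside }E.\tag{15}$$

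Recall that tails correspond to the patterns $110$ and $100$. Each tail of $y$ therefore either lies within distance 1 of $w$, or is also a tail of both $x$ and $\hat x$ and carries the same sequence in all three.

Consider a tail of $y$ and a tail of the same colour of $x$ or $\hat x$, both within distance $C_4S$ of $z$. Outside $E$, either they start at the same position with the same sequence, or they start at least $c_1r/10$ apart.

Take $C_4$ large enough that Lemma 10(a) applies throughout the region where the three driven evolutions can differ, and in a neighbourhood of it. Since $D=o(r)$, two tails of the second kind never come within distance 1 there. Elsewhere the evolutions, including their marks, coincide. Thus the hypothesis of Lemma 8 holds at every step, for both comparisons. This proves (15).

For every outcome, $Y$, $F$ and $\hat F$ differ from one another by at most $O_z$. Hence
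$$\max(\hat F-F,0)\le Y-F+2\cdot\mathbf 1_EO_z.$$
Since $y$ is a function of $x$, and $\xi$ is independent of $x$,
$$\mathbb E[Y-F]=\mathbb E[h(y)-h(x)]\le\mathbb E\operatorname{osc}_{z,6r}h(X^r).$$
Now $\mathrm{Inf}_k(F)=2\,\mathbb E\max(\hat F-F,0)$, so (12) gives
$$\mathrm{Inf}_k(F)\le2\,\mathbb E\operatorname{osc}_{z,6r}h(X^r)+o(1)\,\Delta_{\lambda_0}(z).$$
Average over $z\in[kr,(k+1)r)$, sum over $k$, and use (11). As $L$ is fixed, we obtain $I\le2J_r(h)+o(1)I$. Thus $I\le3J_r(h)$ for large $r$.

Together with (14), this gives $J_S(f)\le3(CL^{-\gamma_1}+o(1))J_r(h)$. Choose $L$ large, and then $r_0$ large. ∎

### 5.4 The contradiction

Let $t=L^nr_0$, $f(x)=\mathbf 1\{0\in B(x)\}$ and $\theta(p)=\mathbb E_pf(X^t)$. Put $h=M^{t-r_0}f$ and $\varphi=M^tf$. The oscillation of $f$ is 1 on every window containing cells 0 and 1, so $J_t(f)\ge1$. Applying Proposition 13 $n$ times gives
$$J_{r_0}(h)\ge2^n\qquad\text{for all }p\in[1/2,p_1].\tag{16}$$

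Fix $z$, and let $x^{(\sigma)}$ be $X^0$ with $\sigma$ written on $[z-8r_0,z+8r_0]$. Under the coupling of Lemma 9, the evolution of $x^{(1)}$ at time $r_0$ dominates $X^{r_0}$. It also equals 1 on $[z-7r_0,z+7r_0]$. It therefore dominates every modification of $X^{r_0}$ inside $[z-6r_0,z+6r_0]$. The reverse holds for $x^{(0)}$. Consequently,
$$\mathbb E_p\operatorname{osc}_{z,6r_0}h(X^{r_0})
\le\mathbb E_p\big[\varphi(x^{(1)})-\varphi(x^{(0)})\big]
\le(1-p_1)^{-17r_0}\sum_{|i-z|\le8r_0}\mathbb E_p\nabla_i\varphi(X^0).$$
For the last inequality, change the bits from 0 to 1 one at a time. Each intermediate pattern in the window has probability at least $(1-p_1)^{17r_0}$, and $\nabla_i\varphi\ge0$.

Sum over $z$ and use Russo's formula and (16). We obtain $\theta'(p)\ge c\,2^n$ throughout $[1/2,p_1]$, with $c>0$ independent of $n$. For large $n$ this contradicts $0\le\theta\le1$.

Thus (A) is false, and Lemma 11 proves Theorem 2. ∎

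## 6. Rings, and the remaining case

**Proof of Corollary 3.** For $t\le(n-1)/6$, the state of a cell at time $t$ has the same law on the ring as on $\mathbb Z$. Constant configurations are absorbing. A union bound over the $n$ cells, with $t$ a large enough power of $\log n$, proves the first statement.

For the second, apply Theorem 1 and the same union bound with $p=k/n$ and $t=\lfloor(n-1)/6\rfloor$. Then condition on having exactly $k$ ones. This event has probability at least $1/(n+1)$, because $k$ is a mode of the binomial distribution. ∎

**The GKL rule.** This rule is given by $x_i'=x_{i+1}\vee x_{i+3}$ if $x_i=1$, and $x'_i=x_{i-1}\wedge x_{i-3}$ if $x_i=0$. It does not preserve $\preceq$. Indeed, let $x$ be the indicator of $(-\infty,0]\cup\{3\}$, and let $y$ be $x$ with cell 1 changed to 1. Then $x\le y$, but $0\in B(x')$ and $0\notin B(y')$. Our proof therefore does not cover GKL, and that case of the conjecture remains open.
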